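\documentclass[10pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Xr}{X_{\rm reg}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Per}{Per}
\newenvironment{pf}[1][Proof]{\par\smallskip\noindent{\it #1.\ }}{\hfill$\square$\par\medskip}

\title{Allen-Cahn Approximation of Mean Curvature Flow\\ in Alexandrov spaces, integral Brakke flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

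\begin{document}
\maketitle

\begin{abstract}
\noindent We show that on every compact Alexandrov space with curvature bounded below, solutions of the parabolic Allen-Cahn equation with bounded energy subconverge to a Brakke flow with integer multiplicity. The dimension is arbitrary, the singular set may be dense, and the data need not be well prepared. It follows that every set of finite perimeter in such a space starts a global Brakke flow. The result also covers the Neumann problem in an arbitrary convex domain. The main tools are a first variation inequality along convex functions and a local almost monotonicity formula, which keeps the energy from concentrating on the singular set.
\end{abstract}

\section{Introduction}

Let $X$ be a compact Alexandrov space of dimension $N\ge2$ with curvature bounded below, and let $m=\Ha^N$. We assume that $X$ has no boundary; spaces with boundary are treated at the end by doubling. We study the Allen-Cahn equation
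\begin{equation}\label{AC}
\pa_tu^\e=\Delta u^\e-\frac1{\e^2}f(u^\e)\quad\text{in }X\times(0,\infty),\qquad u^\e(\cdot,0)=u^\e_0,
\end{equation}
where $f=F'$, $F(u)=\frac12(1-u^2)^2$, and $\e$ runs through a sequence tending to $0$. The energy density, the discrepancy and the energy measure are
\[
E^\e:=\frac\e2|\n u^\e|^2+\frac1\e F(u^\e),\qquad
\xi^\e:=\frac\e2|\n u^\e|^2-\frac1\e F(u^\e),\qquad \mu^\e_t:=E^\e(\cdot,t)\,m .
\]
We put $\Phi(u):=u-u^3/3$ and $\sigma:=\Phi(1)-\Phi(-1)=4/3$. On the initial data we only ask that
\[
u_0^\e\in W^{1,2}(X),\qquad |u^\e_0|\le1,\qquad \mu^\e_0(X)\le C_0 .\leqno(H)
\]

In Euclidean space, Ilmanen \cite{Il} proved that the measures $\mu^\e_t$ subconverge to a mean curvature flow in the sense of Brakke \cite{Br}. Soner \cite{So} treated general data, and Tonegawa \cite{To} proved integrality, after the stationary case \cite{HT}. Pisante and Punzo \cite{PP1,PP2} obtained rectifiable Brakke flows on Riemannian manifolds. Their idea is that Huisken's exact monotonicity formula is not needed: an asymptotic upper bound for the discrepancy gives a \emph{local almost monotonicity formula}, and this controls the measures at small scales. For the Neumann problem, convergence is known in smooth strictly convex domains \cite{MT} and in general smooth domains \cite{Ka}; see \cite{LPS} for recent stationary results on manifolds with boundary. All these works need a smooth ambient space.

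Here we consider the existence of Brakke flows, and the convergence of \eqref{AC}, in singular spaces with a lower curvature bound. Examples are boundaries of convex bodies, orbifolds, and limits of manifolds with sectional curvature bounded below. The singular set can be dense, and in the natural charts the metric is only $BV$. Under synthetic Ricci bounds, Mondino and Semola \cite{MS} proved that perimeter minimizers have vanishing mean curvature in the sense of Laplacian comparison. Recently Gigli and Violo \cite{GV} defined a mean curvature vector for almost every level set of suitable functions, and they point out that their construction does not apply to a prescribed hypersurface. To our knowledge, no existence or convergence theorem for Brakke flows was available on general Alexandrov spaces.

We prove both (Theorem \ref{main} and Corollary \ref{exist}). Under $(H)$, along a subsequence, $\mu^\e_t\to\mu_t$ for all $t\ge0$ and $\xi^\e\to0$ in $L^1$. For a.e.\ $t$ the measure $\sigma^{-1}\mu_t$ is $(N-1)$-rectifiable with integer multiplicity. There is a square integrable normal field $H$ such that
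\begin{equation}\label{Brakke}
\mu_t(\psi)-\mu_s(\psi)\le\int_s^t\!\!\int_X\big\{-\psi|H|^2+\la\n\psi,H\ra\big\}\,d\mu_\tau\,d\tau
\end{equation}
for all $0\le s<t$ and all $\psi\ge0$ of class $C^1$. Moreover, $H$ is a mean curvature of $\mu=\mu_t$, in the sense that
\begin{equation}\label{MC}
\int_X\big\{\la\n^\top\psi,\n\phi\ra+\psi\la H,\n\phi\ra+(N-1)\Lambda\psi\big\}\,d\mu\le0
\end{equation}
whenever $\phi$ is $\Lambda$-convex and of class $C^1$ near $\supp\psi$ (see Section \ref{back} for the definitions). Condition \eqref{MC} is modelled on the quasigeodesics of Perelman and Petrunin \cite{Pet1}. On a smooth manifold it is equivalent to the first variation formula. On a singular space it also allows interfaces that lie along creases (Remark \ref{rem}).

We follow the idea of \cite{PP1,PP2}. First we prove $\xi^\e\le C\e(1+1/t)$, a parabolic form of Modica's estimate \cite{Mo}. This makes the stress tensor almost nonnegative, so that it can be paired with the Hessian of a convex function. That Hessian is only a measure, and justifying the pairing is the main technical step (Section \ref{fv}). We then insert the convex functions constructed by Nepechiy \cite{Ne} and obtain a local almost monotonicity formula at every point, singular or not. It shows that no energy is left on the singular set.

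Our formula loses an arbitrarily small power of the radius, so, unlike the one in \cite{PP2}, it does not yield the Clearing-Out Lemma. We derive that lemma from the discrepancy bound, by a diffuse version of the volume estimates for tubes around minimal hypersurfaces (compare \cite{Di}). Rectifiability and the vanishing of the discrepancy are then read off the limit stress tensor, as in Ambrosio and Soner \cite{AS}, by means of a theorem from \cite{ADHR}. Integrality is proved on time slices, as in \cite{Sato}, using Allard's strong constancy lemma \cite{Al}.

Finally, we indicate the limits of the result. We treat only the quartic potential, and we do not discuss uniqueness or regularity of the flow. The discrepancy bound uses only a lower Ricci bound, but from Section \ref{fv} on we need convex functions. We therefore do not obtain the theorem on general RCD spaces.

\section{Mathematical background: charts, convex functions, second order calculus, mean curvature}\label{back}

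A function on an open set $U\subset X$ is \emph{$\Lambda$-convex} if it is locally Lipschitz and has second derivative at least $\Lambda$ along unit speed geodesics in $U$. A point is \emph{regular} if its tangent cone is $\R^N$, and $\Xr$ is the set of regular points. We use the following geometric facts.

\begin{itemize}
\item[$(A_1)$] $C^{-1}r^N\le m(B_r(p))\le Cr^N$ for $r\le1$, and $X\setminus\Xr$ has Hausdorff dimension at most $N-2$ \cite{BGP}.

\item[$(A_2)$] (\cite{OS,Pe,KMS}; see also \cite{AB}.) The tangent cones form a continuous Euclidean vector bundle over $\Xr$. Every regular point has a neighborhood with a bi-Lipschitz chart $x=(x^1,\dots,x^N)$ onto an open subset of $\R^N$. The $x^i$ are averaged distance functions. Each $-x^i$ is $\Lambda$-convex for some $\Lambda\in\R$, and the $\n x^i$ form a continuous frame over the regular points. With $g^{ij}=\la\n x^i,\n x^j\ra$, one has $dm=\sqrt{\det g_{ij}}\,dx$, and $\n v=\sum_i\pa_iv\,\n x^i$ a.e.\ for Lipschitz $v$. If a linear change makes $g(p)=I$ at a regular point $p$, the bi-Lipschitz constant of the chart on $B_r(p)$ tends to $1$ as $r\to0$.

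\item[$(A_3)$] Near every $p\in X$ there is a $1$-convex function $\phi_p$ with $\phi_p=(\frac12+o(1))\,d(p,\cdot)^2$ at $p$ \cite{Ne}.

\item[$(A_4)$] From every point and in every direction there issues a quasigeodesic, defined on $[0,\infty)$. This is a unit speed curve along which every $\Lambda$-convex function is $\Lambda$-convex \cite{Pet1}.
\end{itemize}

A Lipschitz function is \emph{of class $C^1$} if its gradient agrees a.e.\ with a continuous section over the regular points of its domain. Smooth functions of averaged distance functions have this property, so the class is dense in $C(X)$.

\smallskip
The space $(X,d,m)$ is ${\rm RCD}(-\kappa,N)$ for some $\kappa\ge0$ \cite{Pet2,ZZ,GKO}. Let $P_t$ be the heat semigroup, $\mathcal W:=W^{1,2}\cap L^\infty$, and $\mathcal D:=D(\Delta)\cap{\rm Lip}(X)$. Write $\|a\|_{1,1}:=\int(|a|+|\n a|)\,dm$. We use the following analytic facts.

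\begin{itemize}
\item[$(B_1)$] (\cite{AGS,Sa}.) The heat kernel is positive, $|\n P_tv|\le e^{\kappa t}P_t|\n v|$ for $v\in W^{1,2}$, and ${\rm Lip}(P_tv)\le Ct^{-1/2}\|v\|_\infty$ for $t\le1$. A Sobolev function with $|\n v|\le L$ is $L$-Lipschitz.

\item[$(B_2)$] (\cite{Gi,Han,DG}.) Every $v\in\mathcal D$ has a Hessian in $L^2$, and $\tr\Hess v=\Delta v$. For $v,h\in\mathcal D$ the function $\la\n v,\n h\ra$ lies in $\mathcal W$, with gradient $\Hess v(\n h)+\Hess h(\n v)$. There are Lipschitz cut-off functions with bounded Laplacian \cite{AMS}.

\item[$(B_3)$] Let $K\subset X$ be compact and convex with nonempty interior, and let $V$ be Lipschitz and $\Lambda$-convex on $K$. Then $(K,d,e^{-V}m)$ is ${\rm RCD}(\Lambda-\kappa,\infty)$ \cite{AGS}. Hence \cite{Sa,AMS}, for $v\in\mathcal D$ and $0\le b\in\mathcal W$ supported in the interior of $K$,
\[
\int\Big\{\Delta_Vv\,\big(b\Delta_Vv+\la\n b,\n v\ra\big)-\tfrac12\la\n b,\n|\n v|^2\ra\Big\}e^{-V}dm\ge(\Lambda-\kappa)\int b|\n v|^2e^{-V}dm,
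\]
where $\Delta_Vv=\Delta v-\la\n V,\n v\ra$.

\item[$(B_4)$] For $p\in\Xr$ and $\delta>0$ there is $R\in(0,1]$ with the following property. For all $z\in B_R(p)$ and $r\le R$ there are $h_1,\dots,h_N\in\mathcal D$ whose Gram matrix $\Gamma=(\la\n h_i,\n h_j\ra)$ satisfies
\[
\int_{B_{2r}(z)}\big(|\Gamma-I|+r|\n\Gamma|\big)\,dm\le\delta r^N .
\]
These are the harmonic splitting maps of \cite{CC,BPS}, multiplied by a cut-off. They exist because these balls are almost Euclidean by $(A_2)$.

\item[$(B_5)$] (Boxing inequality, see \cite{KKST}.) If $a\in\mathcal W$, the set $\{a\ge1/2\}$ is covered, up to an $m$-null set, by balls with $\sum_ir_i^{N-1}\le C\|a\|_{1,1}$, where $C=C(X)$.
\end{itemize}

A finite measure $\mu$ is \emph{rectifiable} if $\mu=\theta\,\Ha^{N-1}\lfloor\Sigma$ with $\Sigma$ countably $(N-1)$-rectifiable. It is \emph{integer rectifiable} if $\theta$ has integer values. At $\mu$-a.e.\ point, $\theta$ is the $(N-1)$-density of $\mu$ \cite{Ki}. Such a measure is concentrated on $\Xr$. Its approximate tangent plane in a chart defines a hyperplane of the tangent cone, independent of the chart because transition maps are differentiable at regular points. We write $\pm\nu$ for the unit normal and $Y^\top:=Y-\la Y,\nu\ra\nu$.

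A \emph{test triple} $(\phi,\Lambda,\psi)$ consists of a $\Lambda$-convex function $\phi$ of class $C^1$ on an open set $U$ and a function $\psi\ge0$ of class $C^1$ with compact support in $U$. A field $H\in L^1(\mu)$ is a \emph{mean curvature} of $\mu$ if \eqref{MC} holds for all test triples.

\begin{remark}\label{rem}\rm
Let $X$ be smooth and let $V$ be the varifold of $\mu$. The identity $\delta V=-H\mu$, tested with $\psi\n\phi$, gives \eqref{MC}. Conversely, use \eqref{MC} with $\phi=\pm x^i$ and $\Lambda=-Cr$, where $x^i$ are normal coordinates on a ball of radius $r$. Then $\delta V+H\mu$ is a measure dominated by $Cr\mu$. Since $r$ is arbitrary, it vanishes.

On a singular space $H$ need not be unique. On the double of the flat unit disk, the rim is a limit of concentric circles from either sheet. Hence both unit normals, and all their convex combinations, are mean curvatures of the rim.
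\end{remark}

We shall need two results from measure theory. The first is contained in \cite[Proposition 3.1]{ADHR}.

\begin{theorem}\label{adhr}
Let $\mathsf T$ be a matrix valued Radon measure on an open subset of $\R^N$. Suppose that $\di\mathsf T$ is a Radon measure and that $d\mathsf T/d|\mathsf T|$ has rank at least $N-1$ a.e. Then $|\mathsf T|\ll\Ha^{N-1}$, and the restriction of $|\mathsf T|$ to the set where its upper $(N-1)$-density is positive is rectifiable.
\end{theorem}

\begin{lemma}\label{pairs}
Let $\mu^n\to\mu$ weakly on $X$, all these measures being concentrated on $\Xr$. Let $Y^n$ be vector or tensor fields with $\sup_n\int|Y^n|^2d\mu^n<\infty$. Then there is $Y\in L^2(\mu)$ such that, along a subsequence, $\int\la Y^n,Z\ra d\mu^n\to\int\la Y,Z\ra d\mu$ for every bounded continuous section $Z$ over $\Xr$. The same holds on $X\times[0,T]$.
\end{lemma}

\begin{pf}
By the portmanteau theorem, $\mu^n\to\mu$ against bounded continuous functions on $\Xr$. In a local continuous orthonormal frame the claim is thus the compactness of measure-function pairs \cite{Hu}. Use a countable partition of unity and a diagonal argument. The tails are uniformly small by the Cauchy-Schwarz inequality.
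\end{pf}

\section{Upper bound for the discrepancy}

We omit the index $\e$ when it is fixed, and write $\Box:=\pa_t-\Delta$. By semigroup theory, \eqref{AC} has a unique solution with $|u|\le1$. It is continuous on $[0,\infty)$ and $C^1$ on $(0,\infty)$ with values in $W^{1,2}$. By Duhamel's formula and $(B_1)$, $u(t)\in\mathcal D$ for $t>0$, with Lipschitz constants locally bounded in $t$. We discard the trivial solutions $u\equiv\pm1$. Then $|u|<1$ for $t>0$, because $1\mp u\ge e^{-4t/\e^2}P_t(1\mp u_0)$.

Put $J^\e:=-\e\,\pa_tu\,\n u$. For Lipschitz $\psi$, integration by parts gives
\begin{equation}\label{energy}
\frac d{dt}\mu^\e_t(\psi)=\int_X\big\{-\psi\,\e|\pa_tu|^2+\la\n\psi,J^\e\ra\big\}\,dm .
\end{equation}
In particular,
\begin{equation}\label{diss}
\mu^\e_t(X)+\int_0^t\!\!\int_X\e|\pa_tu|^2\,dm\,d\tau\le C_0 .
\end{equation}
Define
\[
y:={\rm artanh}\,u,\qquad \ell(y):=1+\log\cosh y,\qquad\lambda(t):=\kappa+\frac1{2t}.
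\]

\begin{proposition}\label{grad}
For every $t>0$, a.e.\ in $X$,
\begin{equation}\label{modica}
\e^2|\n y|^2\le1+\e^2\lambda\,\ell(y),\qquad\qquad\xi^\e\le\e\lambda .
\end{equation}
\end{proposition}

\begin{pf}
Fix $0<s<T$. On $X\times[s,T]$ the function $u$ stays in a compact subinterval of $(-1,1)$ and $|\n u|$ is bounded. For $a>0$ let
\[
\bar\lambda:=\kappa+\frac1{2(t-s+a)},\qquad p:=\big(1+\e^2\bar\lambda\,\ell(y)\big)^{1/2},\qquad G(u,t):=\frac{1-u^2}\e\,p .
\]
If $a$ is small, then $|\n u|\le G$ at time $s$.

{\it Step} 1. By the chain rule,
\begin{equation}\label{G}
\Box G+\Big(\frac{f'(u)}{\e^2}-\kappa\Big)G=\mathcal R\,G-G_{uu}\big(|\n u|^2-G^2\big),
\end{equation}
where
\[
\mathcal R=\frac{p_t}p-\kappa+G\,\pa_u\Big(\frac f{\e^2G}-G_u\Big)
=\frac{p_t}p-\kappa+\frac p{\e^2}\,\pa_y\Big[2u\Big(p-\frac1p\Big)-p_y\Big].
\]
We have $pp_y=\frac12\e^2\bar\lambda u$ and $pp_{yy}\le\frac12\e^2\bar\lambda(1-u^2)$. So the last term of $\mathcal R$ is
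\[
\e^{-2}\big[2(1-u^2)(p^2-1)+2u\,pp_y(1+p^{-2})-pp_{yy}\big]\ge\bar\lambda\big[\tfrac32(1-u^2)+u^2\big]\ge\bar\lambda .
\]
Since $\bar\lambda'=-2(\bar\lambda-\kappa)^2$, we also have $p_t/p\ge\bar\lambda'/(2\bar\lambda)\ge\kappa-\bar\lambda$. Hence $\mathcal R\ge0$.

{\it Step} 2. Let $b:=G_{uu}(|\n u|+G)$, which is bounded. Choose $L$ so large that $c:=L-f'(u)/\e^2$ and $c+b$ are nonnegative. Let $Q_t:=e^{(\kappa-L)t}P_t$. Duhamel's formula for $\Box u+Lu=Lu-f(u)/\e^2$ and $(B_1)$ give
\[
|\n u|(t)\le Q_{t-s}|\n u|(s)+\int_s^tQ_{t-\tau}\big(c|\n u|\big)\,d\tau .
\]
Subtract Duhamel's formula for \eqref{G}. The function $w:=|\n u|-G$ then satisfies
\[
w(t)\le\int_s^tQ_{t-\tau}\big((c+b)w\big)\,d\tau .
\]
Thus $\|w^+(t)\|_{L^1}\le C\int_s^t\|w^+\|_{L^1}d\tau$, and $w\le0$ by Gronwall's lemma. Letting $a\to0$ and $s\to0$ we obtain the first inequality. The second follows from $\xi^\e=\e^{-1}F(u)(\e^2|\n y|^2-1)$ and $F(u)\ell(y)\le1$.
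\end{pf}

\section{Limit measures and clearing out}

We begin with the semidecreasing argument of \cite{Il,PP2}.

\begin{proposition}\label{limit}
Assume $(H)$. There are a subsequence $\e_n$, measures $\mu_t$ and sets $\Omega_t\subset X$ such that, for every $t\ge0$, $\mu_t^{\e_n}\to\mu_t$ weakly and $u^{\e_n}(t)\to2\chi_{\Omega_t}-1$ in $L^1$. Moreover,
\begin{equation}\label{phase}
\sigma\Per(\Omega_t,\cdot)\le\mu_t,\qquad \sigma\, m(\Omega_t\triangle\Omega_s)\le C_0\sqrt{2|t-s|}.
\end{equation}
\end{proposition}

\begin{pf}
For a positive Lipschitz $\psi$, \eqref{energy} gives
\[
\frac d{dt}\mu^\e_t(\psi)\le\int\e|\n u|^2\frac{|\n\psi|^2}{4\psi}\,dm\le C(\psi).
\]
Apply Helly's theorem to $\mu^\e_t(\psi)-C(\psi)t$, for a countable family of such $\psi$ with dense span in $C(X)$. This yields $\mu_t$.

Next, $|\n\Phi(u)|\le E^\e$, and $\|\Phi(u(t))-\Phi(u(s))\|_{L^1}\le C_0\sqrt{2|t-s|}$ by \eqref{diss}. Also $\int F(u)\,dm\le\e C_0$. The remaining claims follow from compactness and lower semicontinuity in $BV$, and from the Arzel\`a-Ascoli theorem.
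\end{pf}

From now on $\e_n$ and $\mu_t$ are as in Proposition \ref{limit}. The next statement is our Clearing-Out Lemma: the energy disappears outside a compact set of finite area.

\begin{lemma}\label{clear}
For every $t>0$ we have $\Ha^{N-1}(\supp\mu_t)<\infty$.
\end{lemma}

\begin{pf}
{\it Step} 1. Let $\beta(y):=\ell(y)+u^2/4$. Then $\beta'=\frac32\Phi(u)$ and $\beta''=\frac32(1-u^2)^2$, so that $|u|\le|\beta'|\le\min\{1,\frac32|u|\}$ and $u\beta'\ge0$. Put $\rho:=\e\beta(y)$ and $q:=\e^2|\n y|^2$. By \eqref{modica},
\begin{equation}\label{rho}
|\n\rho|^2\le q\le1+\e\lambda\rho .
\end{equation}
Equation \eqref{AC} reads $\Box y=2u(1-q)/\e^2$. For $\e\le r\le1$, the function $w:=e^{-\rho/r}$ therefore solves
\[
\Box w=-\frac w{r^2}\Big[(\beta')^2+\Big(\frac{2r}\e u\beta'-(\beta')^2\Big)(1-q)\Big]+\frac{3w}{2r}\,\e|\n u|^2 .
\]
The coefficient of $1-q$ lies in $[0,2r/\e]$. Also $(\beta')^2\ge u^2\ge\frac12-\e E^\e$. Using \eqref{rho} and $2se^{-s}\le1$ we get
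\[
\Box w\le-\frac w{2r^2}+\frac4rE^\e+\lambda .
\]
Integrate over $X$, and then in time from $t/2$ to $t$. This gives
\begin{equation}\label{tube}
\int_Xe^{-\rho(\cdot,t)/r}dm\le m(X)e^{-t/(4r^2)}+8C_0r+2r^2\lambda(t/2)\,m(X)\le C(t)\,r .
\end{equation}

{\it Step} 2. By \eqref{rho}, a subsequence of $\min\{\rho(\cdot,t),1\}$ converges uniformly to a $1$-Lipschitz function. Let $Z$ be its zero set. By \eqref{tube}, the $r$-neighborhood of $Z$ has measure at most $Cr$ for all small $r$. Hence $\Ha^{N-1}(Z)<\infty$ by $(A_1)$.

On a compact set disjoint from $Z$ we eventually have $\rho\ge\delta>0$. There
\[
E^\e=\frac2\e F(u)+\xi^\e\le\frac C\e e^{-4\delta/\e}+\e\lambda\to0 .
\]
So $\supp\mu_t\subset Z$.
\end{pf}

\section{First variation along convex functions}\label{fv}

Let $\mathcal S$ be the space of tensor fields of the form
\[
S=aI+\sum_ka_k\,\n v_k\otimes\n v_k\qquad(a,a_k\in\mathcal W,\ v_k\in\mathcal D),
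\]
the sum being finite. Define the $L^2$ vector field
\[
\di S:=\n a+\sum_k\Big\{\big(\la\n a_k,\n v_k\ra+a_k\Delta v_k\big)\n v_k+a_k\Hess v_k(\n v_k)\Big\}.
\]
It does not depend on the representation of $S$. Indeed, since $\Delta v_k=\tr\Hess v_k$, it is the trace of the tensor $\n S$ computed by the Leibniz rule. By $(B_2)$, for $h\in\mathcal D$,
\[
(\n_ZS)(\n h,\n h)=\big\la Z,\n[S(\n h,\n h)]\big\ra-2S(\Hess h(Z),\n h),
\]
and the gradients of such $h$ generate the tangent module. So $S$ determines $\n S$.

\begin{proposition}\label{key}
Let $\phi$ be Lipschitz and $\Lambda$-convex on an open set $U$. Let $S\in\mathcal S$ be nonnegative definite a.e. Then, for every Lipschitz $\psi\ge0$ with compact support in $U$,
\[
\int_X\big\{S(\n\psi,\n\phi)+\psi\la\di S,\n\phi\ra+\Lambda\psi\tr S\big\}\,dm\le0 .
\]
\end{proposition}

Step 1 below is the weighted measure argument of Sturm and Ketterer (see \cite{Ke}; measure valued Hessians are studied in \cite{AB,BG}). It handles tensors of rank one. The remaining steps decompose $S$ in Sobolev frames. Such frames can degenerate, and we show that this costs nothing.

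\begin{pf}
For $S'\in\mathcal S$ with compact support in $U$, set
\[
\mathcal L(S'):=-\int\big\{\la\di S',\n\phi\ra+\Lambda\tr S'\big\}\,dm .
\]
We must prove $\mathcal L(\psi S)\ge0$. Let $\mathcal W_+$ be the set of nonnegative elements of $\mathcal W$ with compact support in $U$. Since $S$ is bounded and $\di S\in L^2$,
\begin{equation}\label{cont}
|\mathcal L(aS)|\le C\big(\|a\|_{1,1}+\|a\|_{L^2}\big)\qquad(a\in\mathcal W_+).
\end{equation}

{\it Step} 1. We claim that $\mathcal L(a\n v\otimes\n v)\ge0$ for $a\in\mathcal W_+$ and $v\in\mathcal D$.

Sublevel sets of the functions in $(A_3)$ are arbitrarily small compact convex neighborhoods. By a partition of unity and a cut-off, we may assume that $a$ and $v$ are supported in the interior of such a set $K\subset U$. Apply $(B_3)$ with $V=n\phi$ and $b=ae^{n\phi}$:
\begin{multline*}
\int\Big\{\big(\Delta v-n\la\n\phi,\n v\ra\big)\big(a\Delta v+\la\n a,\n v\ra\big)-\Hess v(\n v,\n a+na\n\phi)\Big\}dm\\
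\ge(n\Lambda-\kappa)\int a|\n v|^2dm .
\end{multline*}
Divide by $n$ and let $n\to\infty$ to obtain the claim.

{\it Step} 2. Let $\mathcal G$ be the set of $\chi\in\mathcal W$, $\chi\ge0$, such that $\mathcal L(a\chi S)\ge0$ for all $a\in\mathcal W_+$. It is closed under sums and under multiplication by nonnegative elements of $\mathcal W$. Let $h=(h_1,\dots,h_N)\in\mathcal D^N$ have Gram matrix $\Gamma$. We claim that
\[
\chi:=(1-2|\Gamma-I|)^+\in\mathcal G .
\]

Let $\Xi$ be a smooth map of symmetric matrices with $\Xi(\Gamma)=\Gamma^{-1}$ for $|\Gamma-I|\le\frac12$. The matrix $A:=\Xi(\Gamma)\big(S(\n h_i,\n h_j)\big)\Xi(\Gamma)$ is nonnegative and has entries in $\mathcal W$. Where $\chi>0$ the $\n h_i$ form a basis, and $S=\sum A_{ij}\n h_i\otimes\n h_j$.

For $\eta>0$, the matrix $A+\eta I$ ranges in a compact set of positive definite matrices. On such a set every matrix $B$ can be written as a finite sum $\sum_k\gamma_k(B)\zeta_k\otimes\zeta_k$, with fixed $\zeta_k\in\R^N$ and smooth $\gamma_k\ge0$ \cite{Na}. Hence
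\[
a\chi\Big(S+\eta\sum_i\n h_i\otimes\n h_i\Big)=\sum_ka\chi\,\gamma_k(A+\eta I)\,\n(\zeta_k\cdot h)\otimes\n(\zeta_k\cdot h).
\]
Apply Step 1 and let $\eta\to0$.

{\it Step} 3. Fix $p\in\Xr$. Take $\delta=\delta(X)$ small, $R$ as in $(B_4)$, and $B_0:=B_R(p)$. For a ball $B=B_r(z)$ with $r\le1$ put
\[
\eta_B:=\min\{1,(2-d(z,\cdot)/r)^+\},\qquad\text{so that}\quad\|\eta_B\|_{1,1}\le Cr^{N-1}.
\]
If $z\in B_0$ and $r\le R$, take $\Gamma$ from $(B_4)$. Then $\chi_B:=\eta_B(1-2|\Gamma-I|)^+$ belongs to $\mathcal G$ and
\begin{equation}\label{gain}
\|\eta_B-\chi_B\|_{1,1}\le C\delta r^{N-1}.
\end{equation}

For a countable family $\mathcal B$ of balls write $|\mathcal B|:=\sum r_i^{N-1}$. Call $\mathcal B$ \emph{admissible} if its centers lie in $B_0$, $|\mathcal B|\le R^{N-1}$, and some $\chi\in\mathcal G$ satisfies $\chi\ge1$ a.e.\ on $B_0\setminus\bigcup\mathcal B$. The family $\{B_0\}$ is admissible. We claim that there are admissible families with $|\mathcal B|$ arbitrarily small.

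Given an admissible $\mathcal B$, select finitely many of its balls that carry at least $\frac34$ of $|\mathcal B|$. For a selected ball $B$ of radius $r$, \eqref{gain} and $(B_5)$ give a family of size at most $C\delta r^{N-1}$ that covers almost all of $B\cap B_0\cap\{\chi_B\le\frac12\}$. After discarding the balls that miss $B_0$ and doubling the radii, we may center it in $B_0$. Replace each selected ball by its family, and replace $\chi$ by $\chi+2\sum\chi_B$, summing over the selected balls. The new family is admissible, with size at most $(\frac14+C\delta)|\mathcal B|\le\frac12|\mathcal B|$. Iteration proves the claim.

{\it Step} 4. Suppose that $\supp\psi\subset B_0$. Let $\mathcal B=\{B_i\}_{i\ge1}$ be admissible, with function $\chi$. Put
\[
\bar\chi:=\min\{\chi,1\}=\frac{\chi}{\max\{\chi,1\}}\in\mathcal G,\qquad\psi_j:=\psi\Big(1-\sum_{i\le j}\eta_{B_i}\Big)^+ .
\]
Then $\mathcal L(\psi_j\bar\chi S)\ge0$ and $\|\psi-\psi_j\|_{1,1}\le C_\psi|\mathcal B|$. In $B_0$, both $1-\bar\chi$ and $\n\bar\chi$ vanish a.e.\ outside $\bigcup\mathcal B$. On $\bigcup\mathcal B$ we have $\psi_j\to0$ pointwise, and the integral of $|\n\psi_j|$ over this set is at most $C_\psi|\mathcal B|$. By dominated convergence,
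\[
\limsup_{j\to\infty}\|\psi-\psi_j\bar\chi\|_{1,1}\le C_\psi|\mathcal B| .
\]
Since $0\le\psi_j\bar\chi\le\psi$, Step 3 and \eqref{cont} give $\mathcal L(\psi S)\ge0$.

{\it Step} 5. The balls $B_0$ cover an open set $O\supset\Xr$. By a partition of unity, the result holds if $\supp\psi\subset O$. The compact set $X\setminus O$ is $\Ha^{N-1}$-null by $(A_1)$. So it is covered by a finite family $\mathcal B$ with $|\mathcal B|$ as small as we like. Apply the result to $\psi(1-\sum_{B\in\mathcal B}\eta_B)^+$ and use \eqref{cont} again.
\end{pf}

For $t>0$ define the corrected stress tensor
\[
T^\e:=(E^\e+\e\lambda)I-\e\n u\otimes\n u\in\mathcal S .
\]
Its eigenvalues are $E^\e+\e\lambda$, taken $N-1$ times, and $\e\lambda-\xi^\e$. By \eqref{modica},
\begin{equation}\label{eig}
0\le T^\e\le(E^\e+\e\lambda)I,\qquad\tr T^\e\ge(N-1)(E^\e+\e\lambda).
\end{equation}
By $(B_2)$ and \eqref{AC}, $\di T^\e=J^\e$. Hence, for $\phi$ and $\psi$ as in Proposition \ref{key},
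\begin{equation}\label{fve}
\int_X\big\{T^\e(\n\psi,\n\phi)+\psi\la J^\e,\n\phi\ra+\Lambda\psi\tr T^\e\big\}\,dm\le0 .
\end{equation}

\section{Local almost monotonicity formula}

Call $t>0$ a \emph{good time} if $\liminf_n\int\e_n|\pa_tu^{\e_n}(t)|^2dm<\infty$. By \eqref{diss} and Fatou's lemma, a.e.\ time is good. At a good time we pass to a subsequence along which these integrals are bounded. Since
\begin{equation}\label{J}
|J^\e|^2\le2E^\e\,\e|\pa_tu|^2,
\end{equation}
we may also assume that $|J^{\e_n}(t)|\,m$ converges to a finite measure $\alpha$.

Fix a smooth nonincreasing $\gamma$ with $\gamma=1$ on $[0,1]$ and $\gamma=0$ on $[2,\infty)$. For $p\in X$ and small $r$ put
\[
\varrho:=\sqrt{2\phi_p},\qquad I_p(r):=\int\gamma(\varrho/r)\,d\mu_t .
\]

\begin{proposition}\label{mono}
Let $t$ be a good time, $p\in X$ and $0<k<N-1$. For all sufficiently small $r>0$,
\begin{equation}\label{am}
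\frac d{dr}\big(r^{-k}I_p(r)\big)\ge-C(N,k)\,r^{-k}\alpha\big(\bar B_{4r}(p)\big).
\end{equation}
\end{proposition}

\begin{pf}
Write $\phi=\phi_p$ and $d=d(p,\cdot)$. Given $\delta>0$, we have $|\phi-d^2/2|\le\delta d^2$ near $p$. Let $z$ be a regular point near $p$ where $\phi$ is differentiable. Follow a quasigeodesic from $z$ in the direction of $\n\phi(z)$ for a length $d=d(z)$. It ends in $\bar B_{2d}(p)$, so $(A_4)$ gives
\[
(\tfrac12-\delta)d^2+|\n\phi(z)|\,d+\tfrac12d^2\le(\tfrac12+\delta)\,4d^2 .
\]
That is, $|\n\phi|\le(1+5\delta)d$. Choosing $\delta$ small we obtain, a.e.\ near $p$,
\[
\tfrac12d\le\varrho\le2d,\qquad|\n\phi|^2\le\frac{N-1}k\varrho^2 .
\]
Use \eqref{fve} with $\Lambda=1$ and $\psi=\gamma(\varrho/r)$, whose gradient is $\gamma'(\varrho/r)\n\phi/(r\varrho)$. By \eqref{eig},
\[
(N-1)\int\Big\{\gamma(\varrho/r)+\frac\varrho{kr}\gamma'(\varrho/r)\Big\}(E^\e+\e\lambda)\,dm\le Cr\int\psi|J^\e|\,dm .
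\]
In the limit, $kI_p-rI_p'\le Cr\alpha(\bar B_{4r}(p))$, which is \eqref{am}.
\end{pf}

\begin{corollary}\label{nosing}
If $t$ is a good time, then $\mu_t(X\setminus\Xr)=0$.
\end{corollary}

\begin{pf}
Consider the points $p$ with $\alpha(\bar B_r(p))>L\mu_t(\bar B_{5r}(p))$ for some $r\le1$. By the $5r$-covering lemma they form a set of outer $\mu_t$-measure at most $\alpha(X)/L$. So for $\mu_t$-a.e.\ $p$ there is $L$ such that, for small $r$,
\[
\alpha(\bar B_{4r}(p))\le L\mu_t(\bar B_{20r}(p))\le LI_p(40r).
\]
Take $k=N-\frac32$ and $\Theta(r):=r^{-k}I_p(r)$. Then \eqref{am} gives $\Theta'(r)\ge-C\Theta(40r)$. For a small $r_0$ and all $r<r_0$ we get
\[
\Theta(r)\le\Theta(r_0)+C\int_r^{40r_0}\Theta(s)\,ds .
\]
By Gronwall's lemma $\Theta$ is bounded. Thus the upper $k$-density of $\mu_t$ is finite $\mu_t$-a.e., and $\mu_t$ vanishes on $\Ha^k$-null sets. By $(A_1)$, $X\setminus\Xr$ is such a set.
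\end{pf}

\section{Rectifiability and equipartition of energy}\label{rs}

Put
\[
M^\e:=\frac{\e\n u\otimes\n u}{E^\e},\qquad H^\e:=\frac{J^\e}{E^\e}.
\]
Let $t$ be a good time and $\mu:=\mu_t$. By Corollary \ref{nosing} and \eqref{J}, Lemma \ref{pairs} gives limits $M$ and $H$ of these fields along a subsequence. Since $\e|\n u|^2=E^\e+\xi^\e$, \eqref{modica} yields
\begin{equation}\label{M}
M\ge0,\qquad\tr M\le1 .
\end{equation}
For every test triple, \eqref{fve} passes to the limit:
\begin{equation}\label{fvl}
\int\big\{\la(I-M)\n\psi,\n\phi\ra+\psi\la H,\n\phi\ra+\Lambda\psi\,(N-\tr M)\big\}\,d\mu\le0 .
\end{equation}
Fix a countable family of charts as in $(A_2)$ that covers $\Xr$.

\begin{lemma}\label{rect}
Let $\mu$ be a finite measure concentrated on $\Xr$, with $\Ha^{N-1}(\supp\mu)<\infty$. Let $M$ satisfy \eqref{M} and let $H\in L^1(\mu)$. Suppose that in each chart \eqref{fvl} holds for $\phi=-x^i$ and all nonnegative $C^1_c$ functions $\psi$ of the coordinates. Then $\mu$ is rectifiable and $M=\nu\otimes\nu$ $\mu$-a.e.
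\end{lemma}

\begin{pf}
Work in a chart and let
\[
\mathsf A^{ij}:=\la(I-M)\n x^i,\n x^j\ra,\qquad\mathsf T:=\mathsf A\mu .
\]
By \eqref{fvl}, the distribution $\psi\mapsto\sum_j\int\pa_j\psi\,d\mathsf T^{ij}$ differs from a nonnegative distribution by a finite measure. So $\di\mathsf T$ is a Radon measure.

By \eqref{M}, at least $N-1$ eigenvalues of $I-M$ lie in $[\frac12,1]$. Hence $|\mathsf T|$ is comparable to $\mu$, and Theorem \ref{adhr} applies. As $\mu\ll\Ha^{N-1}$ lives on a set of finite $\Ha^{N-1}$-measure, its upper density is positive $\mu$-a.e. Therefore $\mu$ is rectifiable.

At $\mu$-a.e.\ point $p$, the measure $\mu$ has a tangent plane $P$, $p$ is a Lebesgue point of $\mathsf A$, and $|\di\mathsf T|(B_r(p))=O(r^{N-1})$. The blow-up of $\mathsf T$ at $p$ is then divergence free, and it is a positive multiple of $\mathsf A(p)\Ha^{N-1}\lfloor P$. So $\mathsf A(p)$ annihilates the Euclidean normal to $P$. This means $M\nu=\nu$, and \eqref{M} forces $M=\nu\otimes\nu$.
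\end{pf}

By Lemma \ref{clear}, this applies at every good time. In particular $\tr M=1$, so $\int\xi^{\e_n}(t)\,dm\to0$. Together with \eqref{modica} we get, along the chosen subsequence,
\begin{equation}\label{equi}
\|\xi^{\e_n}(t)\|_{L^1(X)}\to0 .
\end{equation}

\section{Integer multiplicity}

\begin{proposition}\label{int}
If $t$ is a good time, then $\sigma^{-1}\mu_t$ is integer rectifiable.
\end{proposition}

We shall reduce the statement to the following lemma in one variable.

\begin{lemma}\label{oned}
Let $I_j$ be compact intervals of length at least $1$, and let $w_j:I_j\to(-1,1)$ be Lipschitz. Put $\omega_j:=1-w_j^2$, and suppose that $\omega_j\to0$ at the endpoints. Assume that
\[
\int_{I_j}\tfrac12\big((w_j')^2+\omega_j^2\big)\to\theta,\qquad\int_{I_j}\big|(w_j')^2-\omega_j^2\big|\to0,
\]
and that $w_j'=a_j+b_j$ with $\|a_j'\|_{L^2}\le C$ and $\|b_j\|_{L^2}\to0$. Then $\theta\in\sigma\mathbb Z$.
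\end{lemma}

\begin{pf}
We drop the index $j$. Since $(|w'|-\omega)^2\le|(w')^2-\omega^2|$, the function $|a|-\omega$ tends to $0$ in $L^2$. Its derivative is bounded in $L^2$, so it also tends to $0$ uniformly. Let
\[
D:=\{|a|<\omega/2\},\qquad S:=\max\{-1,\min\{1,2a/\omega\}\}.
\]
Then $\|\omega\|_{L^2(D)}\to0$, and $Sa=|a|$ outside $D$. Hence $Sw'-\omega\to0$ in $L^2$, and
\[
\int S\,\Phi(w)'=\int S\omega w'\to\theta,\qquad\int\omega^2|S'|\le\int_D\omega\,(2|a'|+|\omega'|)\to0 .
\]

Let $\Psi$ be smooth with $\Psi(s)=\pm\sigma/2$ for $\pm s\ge\frac12$. Then $|\Phi(w)-\Psi(w)|\le C\omega^2$. An integration by parts shows that $\int S\,(\Phi(w)-\Psi(w))'\to0$. Therefore $\int S\,\Psi(w)'\to\theta$.

For large $j$, each component of $\{|w|<\frac12\}$ misses $D$ and has $|w|=\frac12$ at both ends. On it $S$ is constantly $1$ or $-1$. So it contributes $0$ or $\pm\sigma$ to $\int S\,\Psi(w)'$. The rest of the interval contributes nothing, and the integral lies in $\sigma\mathbb Z$.
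\end{pf}

\begin{pf}[Proof of Proposition \ref{int}]
{\it Step} 1. Keep the subsequence of Section \ref{rs}. In a chart let
\[
\mathsf T_n^{il}:=\sqrt{\det g}\;T^{\e_n}(\n x^i,\n x^l).
\]
By \eqref{fve} with $\phi=-x^i$, each component of $-\di\mathsf T_n$ is the sum of a nonnegative measure and a function bounded in $L^1$. Testing with a fixed cut-off bounds the mass of that measure on compact sets. So we may assume that $|\di\mathsf T_n|$ converges to a Radon measure $\varsigma$.

Choose a regular point $p$ where $\mu_t$ has a tangent plane $P$, which is a Lebesgue point of $M=\nu\otimes\nu$, and where $\varsigma(B_r(p))=O(r^{N-1})$. Almost every point is of this kind. After an affine change of coordinates, $p=0$, $g(0)=I$ and $P=\{x_N=0\}$. By $(A_2)$, the density $\theta$ of $\mu_t$ in these coordinates is its intrinsic density at $p$. We must show that $\theta\in\sigma\mathbb Z$.

Let $Q:=(-3,3)^N$ and $r_j\to0$. Write $D=(D',\pa_N)$ for the Euclidean gradient and put
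\[
v_j(x):=u^{\e_{n_j}}(r_jx,t),\qquad\delta_j:=\frac{\e_{n_j}}{r_j},\qquad
\mathsf E_j:=\frac{\delta_j}2|Dv_j|^2+\frac{F(v_j)}{\delta_j},\qquad\mathsf S_j(x):=r_j\mathsf T_{n_j}(r_jx).
\]
Note that $g(r_j\,\cdot)\to I$ in $L^\infty(Q)$. If $n_j$ grows fast enough, then $\delta_j\to0$ and the following hold.
\begin{itemize}
\item[$(a)$] $\mathsf E_j$ is bounded in $L^1(Q)$ and converges weakly to $\theta\,\Ha^{N-1}\lfloor P$.
\item[$(b)$] $\delta_j|D'v_j|^2$ and $\frac{\delta_j}2|Dv_j|^2-F(v_j)/\delta_j$ tend to $0$ in $L^1(Q)$.
\item[$(c)$] $\mathsf S_j-\mathsf E_j(I-e_N\otimes e_N)\to0$ in $L^1(Q)$, and $|\di\mathsf S_j|(Q)\le Cr_j$.
\item[$(d)$] $\di(A_jDv_j)=h_j$ in $Q$, with $A_j\to I$ in $L^\infty$ and $\delta_j^3\int_Qh_j^2\le C$.
\end{itemize}
Indeed, $(b)$ follows from the Lebesgue point property and \eqref{equi}. Then $(c)$ follows from $(b)$ and the bound on $\varsigma$. Property $(d)$ is \eqref{AC} in coordinates, with $h_j=\sqrt{\det g}\,(f(v_j)/\delta_j^2+r_j^2\pa_tu)$. The first term is controlled by $f^2\le8F$. The second contributes at most $C\e_{n_j}^2r_j^{1-N}$, because $t$ is good.

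{\it Step} 2. Let $\zeta\in C^\infty_c(-3,3)$ with $\zeta\ge0$ and $\zeta=1$ on $[-2,2]$. We claim that
\begin{equation}\label{const}
\Theta_j(x'):=\int\zeta(x_N)\,\mathsf E_j(x',x_N)\,dx_N\to\theta\quad\text{in measure on }(-1,1)^{N-1}.
\end{equation}
This is Allard's strong constancy lemma; we give the argument in the form used in \cite{DR}.

Let $\eta\in C_c^\infty((-3,3)^{N-1})$ equal $1$ on $(-1,1)^{N-1}$. By $(c)$,
\[
D'(\eta\Theta_j)=\di Z_j+\varsigma_j\quad\text{in }\R^{N-1}.
\]
Here each $Z_j$ is a bounded matrix field, $\|Z_j\|_{L^1}\to0$, and the $\varsigma_j$ are measures of uniformly bounded mass. All are supported in $\supp\eta$. If $K$ is the gradient of the fundamental solution of the Laplacian in $\R^{N-1}$, then
\[
\eta\Theta_j=K*\di Z_j+K*\varsigma_j .
\]
The first term tends to $0$ in distributions. By the weak $(1,1)$ Calder\'on-Zygmund estimate it also tends to $0$ in measure (for $N=2$ it is just $Z_j$). The second term is precompact in $L^1_{loc}$, and by $(a)$ its limit is $\eta\theta$. This proves \eqref{const}.

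{\it Step} 3. Let $\chi\in C_c^\infty(Q)$ equal $1$ on $[-2,2]^N$, and let $W_j:=\sqrt{\delta_j}\,\chi Dv_j$. Let $R_j$ be the $L^2(\R^N)$ projection of $(I-A_j)W_j$ onto gradient fields, and $U_j:=W_j-R_j$. Then
\[
\di U_j=\sqrt{\delta_j}\,(\chi h_j+A_jDv_j\cdot D\chi),\qquad{\rm curl}\,U_j=\sqrt{\delta_j}\,D\chi\wedge Dv_j .
\]
By $(a)$, $(d)$ and Plancherel's theorem,
\begin{equation}\label{split}
\|R_j\|_{L^2}\to0,\qquad\delta_j\|DU_j\|_{L^2}\le C .
\end{equation}

{\it Step} 4. Use $(a)$, $(b)$, \eqref{const}, \eqref{split} and Chebyshev's inequality. We find $x_j'\in(-1,1)^{N-1}$ with $\Theta_j(x'_j)\to\theta$ such that, on the vertical segment over $x_j'$:
\begin{itemize}
\item the two functions in $(b)$ and $|R_j|^2$ tend to $0$ in $L^1$;
\item the integral of $\zeta\mathsf E_j$ over $\{|x_N|\ge1\}$ tends to $0$;
\item $U_j$ is absolutely continuous and $\delta_j^2\int|\pa_NU_j|^2\le C$.
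\end{itemize}
Pick $s_j^-\in(-2,-1)$ and $s_j^+\in(1,2)$ with $F(v_j(x_j',s_j^\pm))\to0$. On $I_j:=[s_j^-/\delta_j,s_j^+/\delta_j]$ define
\[
w_j(s):=v_j(x_j',\delta_js),\qquad a_j(s):=\sqrt{\delta_j}\,U_j(x_j',\delta_js)\cdot e_N,\qquad b_j(s):=\sqrt{\delta_j}\,R_j(x_j',\delta_js)\cdot e_N .
\]
These functions satisfy the assumptions of Lemma \ref{oned}. Hence $\theta\in\sigma\mathbb Z$.
\end{pf}

\section{The limit is a Brakke flow}

We can now state the main result.

\begin{theorem}\label{main}
Let $X$ be a compact Alexandrov space of dimension $N\ge2$, with curvature bounded below and without boundary. Let $u^\e$ solve \eqref{AC} under assumption $(H)$. Let $\e_n$ and $\{\mu_t\}_{t\ge0}$ be given by Proposition \ref{limit}. Then:
\begin{itemize}
\item[$(i)$] $\xi^{\e_n}\to0$ in $L^1(X\times(0,T))$ for every $T>0$;
\item[$(ii)$] $\sigma^{-1}\mu_t$ is integer rectifiable for a.e.\ $t>0$;
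\item[$(iii)$] there is a vector field $H\in L^2(d\mu_t\,dt)$, with $H^\top=0$ a.e., such that for every test triple \eqref{MC} holds with $\mu=\mu_t$ for a.e.\ $t$;
\item[$(iv)$] with this field, Brakke's inequality \eqref{Brakke} holds for all $0\le s<t$ and all $\psi\ge0$ of class $C^1$.
\end{itemize}
If the $u^\e$ do not depend on time, one can take $H=0$.
\end{theorem}

When $(ii)$--$(iv)$ hold we call $\{\sigma^{-1}\mu_t\}$ an \emph{integral Brakke flow} in $X$. By Remark \ref{rem}, on a smooth manifold this is the usual notion. The last assertion extends the integrality and stationarity theorem of \cite{HT} to Alexandrov spaces.

\begin{corollary}\label{exist}
Let $\Omega\subset X$ have finite perimeter. There are an integral Brakke flow $\{\sigma^{-1}\mu_t\}_{t\ge0}$ and sets $\Omega_t$ satisfying \eqref{phase}, such that $\Omega_0=\Omega$ and $\lim_{t\to0}\mu_t=\mu_0=\sigma\Per(\Omega,\cdot)$.
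\end{corollary}

By \eqref{phase}, this flow cannot vanish as long as both phases have positive volume.

\begin{corollary}\label{bdry}
Let $X$ be a compact Alexandrov space with boundary, of dimension $N\ge2$. For instance, $X$ may be any convex body in $\R^N$, in which case \eqref{AC} is the Neumann problem. Assume $(H)$. Then, along a subsequence, $\mu^\e_t\to\mu_t$ for all $t$, and $\xi^\e\to0$ in $L^1(X\times(0,T))$ for all $T$. For a.e.\ $t$ the measure $\sigma^{-1}\mu_t$ is rectifiable, with multiplicity in $\mathbb N$ off $\pa X$ and in $\frac12\mathbb N$ on $\pa X$. Its symmetric extension to the double of $X$ is an integral Brakke flow.
\end{corollary}

\subsection{Proof of Theorem \ref{main}}

Almost every time is good, so $(ii)$ is Proposition \ref{int}.

Fix $T>0$. The measures $d\mu^{\e_n}_tdt$ converge to $d\mu_tdt$ on $X\times[0,T]$. By Corollary \ref{nosing}, the limit is concentrated on $\Xr\times[0,T]$. By \eqref{diss} and \eqref{J}, Lemma \ref{pairs} applies in space-time to $M^{\e_n}$ and $H^{\e_n}$. Using a diagonal argument in $T$, we now denote by $M$ and $H$ their space-time limits along a subsequence. For stationary solutions $H^\e=0$, so $H=0$.

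By \eqref{modica} and \eqref{diss},
\begin{equation}\label{plus}
\int_0^T\!\!\int_X(\xi^\e)^+dm\,dt\le\int_0^T\min\{C_0,\e\lambda(t)m(X)\}\,dt\to0 .
\end{equation}
Hence $M$ satisfies \eqref{M}. Multiply \eqref{fve} by a nonnegative function in $C_c(0,\infty)$, integrate in time and pass to the limit. We find that, for each test triple, \eqref{fvl} holds with $\mu=\mu_t$ for a.e.\ $t$.

By density in $C^1_c$, the hypothesis of Lemma \ref{rect} involves only countably many triples. So $M=\nu\otimes\nu$ a.e., and \eqref{fvl} becomes \eqref{MC}. Moreover $\tr M=1$, which together with \eqref{plus} gives $(i)$ along the subsequence. The argument applies to any subsequence of $\e_n$, so $(i)$ holds for the whole sequence.

Let $Y$ be a bounded continuous vector field over $\Xr\times[s,t]$, and let $\psi\ge0$ be of class $C^1$. We have
\[
2\la J^\e,Y\ra-\e\la\n u,Y\ra^2\le\e|\pa_tu|^2 .
\]
Multiplying by $\psi$ and passing to the limit,
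\begin{equation}\label{lsc}
\int_s^t\!\!\int_X\psi\big\{2\la H,Y\ra-\la\nu,Y\ra^2\big\}d\mu_\tau d\tau\le\liminf_{n\to\infty}\int_s^t\!\!\int_X\psi\,\e_n|\pa_tu^{\e_n}|^2dm\,d\tau .
\end{equation}
By density, \eqref{lsc} holds for all $Y\in L^2(d\mu_\tau d\tau)$. Take $\psi=1$ and $Y=LH^\top$, and let $L\to\infty$. This gives $H^\top=0$.

Now take $Y=H$. The left side of \eqref{lsc} becomes $\int_s^t\!\int\psi|H|^2d\mu_\tau d\tau$. With $\psi=1$ we get $\|H\|_{L^2}^2\le C_0$, which completes $(iii)$. Finally, integrate \eqref{energy} over $[s,t]$ and let $n\to\infty$. Since $\n\psi$ is a bounded continuous section, we obtain $(iv)$. \hfill$\square$

\subsection{Proof of the corollaries}

\begin{pf}[Proof of Corollary \ref{exist}]
Fix a small $\eta>0$. By the definition of perimeter there is a Lipschitz $w$ with $\|w-\chi_\Omega\|_{L^1}\le\eta^2$ and $\int|\n w|\,dm\le\Per(\Omega)+\eta$. Approximating $|\n w|$, choose a positive Lipschitz $a$ with
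\[
\frac12\int\Big(a+\frac{|\n w|^2}a\Big)dm\le\Per(\Omega)+2\eta .\]
Let $u_c:=\tanh\frac{w-c}{\e a}$. Integrate the energy of $u_c$ over $c\in\R$ and substitute $y=(w-c)/(\e a)$. The result is
\[
\frac\sigma2\int\Big(a+\frac{|\n w|^2}a\Big)dm+O(\e).
\]
So for small $\e$ there is $c\in(2\eta,1-2\eta)$ such that $u_c$ has energy at most $\sigma(\Per(\Omega)+3\eta)/(1-4\eta)$. Outside the set $\{|w-\chi_\Omega|>\eta\}$, which has measure at most $\eta$, these functions converge uniformly to $2\chi_\Omega-1$.

A diagonal sequence therefore satisfies $(H)$, and Proposition \ref{limit} gives $\Omega_0=\Omega$ and $\mu_t(X)\le\sigma\Per(\Omega)$ for all $t$. By \eqref{phase} and lower semicontinuity, $\mu_0$ and every weak limit of $\mu_t$ as $t\to0$ dominate $\sigma\Per(\Omega,\cdot)$. By the mass bound they equal it. Theorem \ref{main} gives the rest.
\end{pf}

\begin{pf}[Proof of Corollary \ref{bdry}]
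By Perelman's doubling theorem (see \cite{Pet1}), the double $\widetilde X$ is an Alexandrov space without boundary. Let $\pi:\widetilde X\to X$ be the folding map. It is $1$-Lipschitz and isometric on each sheet, and $m(\pa X)=0$. So $v\mapsto v\circ\pi$ identifies $W^{1,2}(X)$ with the symmetric functions in $W^{1,2}(\widetilde X)$, and doubles the energy.

The solution on $\widetilde X$ with datum $u_0^\e\circ\pi$ is symmetric by uniqueness, and therefore equals $u^\e\circ\pi$. Apply Theorem \ref{main} to it, and call $\widetilde\mu_t$ the limit. Then $\mu_t=\frac12\pi_\sharp\widetilde\mu_t$. The claims follow because $\pi$ is two-to-one off $\pa X$ and one-to-one on $\pa X$.
\end{pf}

\end{document}
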